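# Universal Level Statistics of Random Quantum Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** For brickwork circuits of independent random two-qubit gates we prove the Bohigas-Giannoni-Schmit conjecture at polynomial depth. Once the depth exceeds a fixed power of the number $n$ of qubits, all joint distributions of level spacings converge to those of the Circular Unitary Ensemble. Polynomially many random gates thus fix the statistics of $2^n$ eigenphases on the scale of a single spacing.

***Introduction.*** The conjecture of Bohigas, Giannoni, and Schmit [1] links chaotic dynamics to random-matrix level statistics. A standard many-body test case is the random quantum circuit, for which it reads: *The eigenphases of a circuit of independent random local gates fluctuate, on the scale of their mean spacing, like those of the Circular Unitary Ensemble (CUE).* The obstacle is that polynomially many random parameters must control exponentially many levels.

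Beyond numerical work [2], evidence is of three kinds. (i) The spectral form factor has been computed for large local dimension [3], for dual-unitary circuits in the thermodynamic limit [4], and by field theory [5]. The rigorous results among these concern times far below the Heisenberg time $2^n$. (ii) Circuits of depth polynomial in $n$ and $k$ reproduce the $k$th moments of the CUE [6–8]. Resolving a level spacing in this way takes exponential depth. (iii) Universality is a theorem for very sparse matrices [9], but these have at least as many random entries as levels. For the Sachdev-Ye-Kitaev model, a local law is known on coarser scales [10]. We know of no earlier result on the level spacings of a circuit of subexponential depth.

In this Letter we prove the conjecture for circuits of polynomial depth. The guiding idea comes from the work of Pluhař and Weidenmüller on quantum graphs [11], which builds on Ref. [12]. One averages over independent phases, isolates a zero mode shared with random-matrix theory, and shows from a mixing property that all other modes are massive. The two spectra can then be compared without computing either. We unroll the circuit into a graph and carry out that program one energy scale at a time, without superintegrals. We also borrow the flow along characteristics [13], the Fock-space form of Gaussian matrices [14], and the view that suppressed crossings produce freeness [15].

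***Circuits.*** Take $n$ qubits on a line, with $n$ even. A layer applies independent Haar-distributed $U(4)$ gates, alternately to the pairs $(1,2),(3,4),\dots$ and $(2,3),(4,5),\dots$. Let $U$ be the product of $d$ independent layers. Its eigenphases $\vartheta_j$ are ordered and continued periodically to $j\in\mathbb Z$. For $O\in C_c^\infty(\mathbb R^\nu)$ put

$$\Phi_n(O)=2^{-n}\sum_{j=1}^{2^n}\mathbb E\,O\Big(\big\{\tfrac{2^n}{2\pi}(\vartheta_{j+l}-\vartheta_j)\big\}_{l=1}^{\nu}\Big).\tag{1}$$

Our result is the following. *There is an absolute constant $C_0$ such that, for any depths $d\ge n^{C_0}$ and all $\nu$ and $O$, $\Phi_n(O)$ converges as $n\to\infty$ to the same limit $\Phi(O)$ as for the CUE.*

Below, $C$ is an absolute constant and $\Lambda$ a factor bounded by $n^C$. Both may change from line to line. We set $s_0=n^{-20}$ and choose three powers of two, $R$, $Q=1/x$ and $M$, in that order, each bounded by a power of $n$. We take $R$ so large that every $\Lambda$ is at most $R^{1/100}$, and $Q$ so large that every factor written $R^C$ is at most $Q^{1/100}$. These exponents $C$ never depend on later choices. We put $N=M2^n$.

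Unless stated otherwise, bounds on random quantities fail with probability smaller than any power of $1/N$. They are made uniform in continuous parameters by a grid of mesh $N^{-C}$. We use concentration of measure on the unitary group [16] and the matrix Khintchine, Hoeffding, Chernoff and Freedman inequalities [17]. In particular, a martingale $\int\sum_aF_a\,dJ_a$ of size at most $N^C$ has norm at most $\Lambda b$ on the event that $\int\sum F_aF_a^*$ and $\int\sum F_a^*F_a$ have norm at most $b^2$.

***Mixing.*** The role of the Perron-Frobenius operator in Ref. [11] is played by the moment operator $\mathbb E\,W^{\otimes k}\otimes\bar W^{\otimes k}$ of a double layer $W$. It has a gap: on the complement of the Haar-invariant vectors its norm is at most $1-(nk)^{-C}$ [6,7].

We split $U=W_M\cdots W_1$ into $M$ independent blocks of nearly equal depth. Let $Z$ be the Pauli matrix of the first qubit. Only two properties of the blocks are used.

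(i) The law of $W_a$ is invariant under left multiplication by unitary functions of $Z$.

(ii) A monomial of degree at most $k$ in the entries of $W_a$ and $\bar W_a$ has its Haar expectation, up to an error $\exp[-d/(3M(nk)^C)]$.

***Averages. Phases.*** We regard the blocks as the vertices of a ring-shaped graph. On $\mathbb C^M\otimes\mathbb C^{2^n}$, with $a$ taken modulo $M$, define

$$\mathcal U=\sum_a|a{+}1\rangle\langle a|\otimes W_a,\qquad \mathcal H=i\,\frac{1-\mathcal U}{1+\mathcal U},\qquad H_t=\mathcal H+\sqrt t\,V.\tag{2}$$

Here $V=\sum_aJ_aV_a$ with $V_a=|a\rangle\langle a|\otimes Z$, and the $J_a$ are independent standard Gaussians. The Cayley transform is used as in Ref. [18]. With $Y=\sqrt tV-u$ we have
$$(H_t-u)(1+\mathcal U)=i[(1-iY)-(1+iY)\mathcal U].$$
Hence $u$ is an eigenvalue of $H_t$ exactly when $1$ is an eigenvalue, of the same multiplicity, of the circuit $U(u)$ obtained by inserting the phases $\exp[2i\arctan(\sqrt tJ_aZ-u)]$ between the blocks. By (i), $U(u)$ has the law of $U$ for every fixed $u$.

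Let $t\le n^{-10}$ and $|u|\le x$. The matrix $-iU'(u)U(u)^{-1}$ is a sum of $M$ conjugates of $-2/[1+(\sqrt tJ_aZ-u)^2]$. All eigenphases therefore move with speed $-2M(1+o(1))$. The eigenvalues $\lambda_i$ of $H_t$ near $u$ are thus $u+(1+o(1))\vartheta_j(u)/2M$.

By phase invariance, $\Phi_n(O)$ is the expected sum of the terms of (1) over $0\le\vartheta_j\le2\pi2^{-n}$, and the expected number of these terms is one. Averaging over $|u|\le x/4$ gives

$$\Phi_n(O)=\frac{2\pi}{xN}\,\mathbb E\sum_{|\lambda_i|\le x/4}O\big(\{N(\lambda_{i+l}-\lambda_i)/\pi\}_l\big)+o(1).\tag{3}$$

We may now study $H_t$, adding the Gaussian term in independent pieces of decreasing size.

***Zero Mode.*** Fix a Hermitian matrix $H$, an energy $E$ and a dyadic scale $\omega<1$. Put $h=(H-E)/\omega$, $G(\zeta)=(h-\zeta)^{-1}$, $K=N\omega$, $\langle X\rangle=\operatorname{Tr}X/K$ and $\|X\|_2^2=\langle X^*X\rangle$. Norms of linear maps on matrices refer to $\|\cdot\|_2$. We introduce the weight and the weighted resolvent

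$$w=\omega+\sum_{y=1,2,4,\dots,1/\omega}\operatorname{Im}G(iy)\ \asymp\ \omega+\frac1{1+|h|},\qquad g=w^{-1/2}Gw^{-1/2}.\tag{4}$$

Then $g(\zeta)-g(\zeta')=(\zeta-\zeta')g(\zeta)wg(\zeta')$, and $\|g\|\le\Lambda$ on $\Omega=\{|\zeta|\le4,\ \operatorname{Im}\zeta\ge s_0/2\}$.

A perturbation may shift the window rigidly. To remove the shift, let $\zeta_*=is_0$ and
$$\ell(X)=\frac{\langle X\operatorname{Im}g(\zeta_*)\rangle}{\langle\operatorname{Im}G(\zeta_*)\rangle},\qquad X^\circ=X-\ell(X)w.$$
Put $B_a=\omega^{-1/2}(w^{1/2}V_aw^{1/2})^\circ$ and $B=\sum J_aB_a$. Let $\Sigma(X)=\sum B_aXB_a$ and $m(\zeta)=\ell(\Sigma(g(\zeta)))$. Let $T(X)$ be the block matrix with $(b,a)$ entry $B_aXB_b$. If $\mathsf B$ denotes the column $(B_a)_a$, both $\Sigma(X)$ and $T(X)$ have the form $\mathsf B^*X\mathsf B$, with the two indices contracted in the first case and open in the second.

The reference matrix is $B_0=(w^{1/2}H_{\rm GUE}w^{1/2})^\circ$, where $H_{\rm GUE}$ is a Gaussian unitary matrix with entries of variance $1/K$. Up to $O(\Lambda/K^2)$, the map $X\mapsto\mathbb EB_0XB_0$ equals the zero mode $\Sigma_0(X)=w\langle wX\rangle$. All other modes are contained in

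$$\mathcal D=\mathbb E\,B\otimes B-v\,\mathbb E\,B_0\otimes B_0,\tag{5}$$

with a real parameter $v$. Replacing $B\otimes B$ and $B_0\otimes B_0$ by $BXB$ and $B_0XB_0$ defines $\mathcal D^\flat X$. Replacing them by $B\langle BX\rangle$ and $B_0\langle B_0X\rangle$ defines $\mathcal D^\sharp X$.

For $\chi\ge0$ let $[\mathcal D]_\chi$ be $K^{-1}$ times the Frobenius norm of $(\chi\otimes\chi)^{1/2}\mathcal D(\chi\otimes\chi)^{1/2}$. Then $[\mathcal D]_1$ is the Hilbert-Schmidt norm of $\mathcal D^\sharp$. We use
$$\chi=\operatorname{Im}g(\zeta_*)+s_0/n,\qquad \sigma=\sup_\Omega\|\mathcal D^\sharp(g(\zeta)-\operatorname{Re}g(\zeta_*))\|_2 .$$
Note that $\mathcal D^\sharp\operatorname{Im}g(\zeta_*)=0$.

We call $H$ *regular* at $(E,\omega)$, with bounds $\alpha,\theta,\delta,\epsilon,\tau$, if for some $v$ and all $\zeta\in\Omega$:

(a) $\langle w\rangle\le\alpha$, $\ \Sigma(1)\le\alpha w+x$, $\ \langle\Sigma(1)\rangle\le\alpha^2$;

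(b) $|m(\zeta)-i|,\ |\langle G(\zeta)\rangle-i|,\ |v-1|\le\theta$;

(c) $\|\Sigma(g)^\circ\|\le x$, $\ \|T(g)\|\le x$;

(d) $\|(\mathcal D^\flat g)^\circ\|_2\le\delta$, $\ \|\mathcal D\|\le\epsilon$, $\ \|\mathcal D^\flat\|\le\epsilon$;

(e) $[\mathcal D]_\chi+Q^{1/10}\sigma\le\tau$.

The core of the proof is the following step. *Let $H$ be regular at $(E,\omega)$ with $\alpha\le n^2$, $\theta\le x^{1/2}$ and $\delta,\epsilon,\tau,1/K\le x^{20}$. Then $H+\sqrt{s_0\omega}\,V$ is regular at $(E',\omega/R)$, where $E'=E+\sqrt{s_0\omega}\,\ell(w^{1/2}Vw^{1/2})$, with bounds*

$$\begin{aligned}&\alpha'=(1+C/n)\alpha+C\log R,\qquad\theta'=\theta+R^Cx,\\ &\delta'=R^{-1/7}\delta+Q(\epsilon+\tau),\qquad \epsilon'=R^{-1/7}\epsilon+Q^3p,\\ &\tau'=(1+C/n)\tau+Q\epsilon/K,\qquad p=\min\{(\tau+K^{-2})^{1/2},\,K^{1/2}\tau\}.\end{aligned}\tag{6}$$

The next three sections prove (6). Its hypotheses give $[\mathcal D]_1\le\Lambda\tau$. They also show that the norm $\gamma$ of the Gram matrix $\langle B_aB_b\rangle$ is at most $\Lambda(\tau+K^{-2})$, and that

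$$\gamma,\quad\|\Sigma-v\Sigma_0\|,\quad\|\mathbb EB\otimes B\|,\quad\|\Sigma(g)^\circ\|_2\ \le\ x^{19}.\tag{7}$$

***Strings.*** Write $J_a=\partial_a+\partial_a^*$ with annihilation operators $\partial_a$ on the Gaussian $L^2$ space. In this section norms are taken on polynomials of degree at most $D\le R^C$, and $P$ denotes a factor $(nD)^C$. The column $\partial=(\partial_a)_a$ has norm at most $\sqrt D$. With $A^*=\partial^*\mathsf B$ we have
$$B=A+A^*,\qquad AgA^*=\Sigma(g)+\partial^*T(g)\partial.$$

Fix $\zeta\in\Omega$. Put $\xi^2=\operatorname{Im}\zeta/\operatorname{Im}m$, $L=\xi gA^*$, $\tilde L=\xi Ag$ and $\mathcal E=\xi^2(AgA^*-mw)$. By (c), $\|\mathcal E\|\le Px$. We have the factorization
$$g^{-1}+q\xi B+q^2\xi^2mw=(1+q\tilde L)g^{-1}(1+qL)-q^2\mathcal E .$$
The inverse is therefore the formal series $\sum_j(-q)^jg_j$, with

$$g_j=\sum L^{i_0}g\tilde L^{l_0}\,\mathcal E\,L^{i_1}g\tilde L^{l_1}\cdots\mathcal E\,L^{i_r}g\tilde L^{l_r}.\tag{8}$$

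The sum runs over $2r+\sum_k(i_k+l_k)=j$. Every statement about $L$ also holds for $\tilde L^*$, which is $L$ built from $g^*$.

The resolvent identity gives $L^*wL=w+\operatorname{Im}\mathcal E/\operatorname{Im}\zeta$, and (a) gives $L^*L\le\Lambda D(w+x)$. With $\beta=1/(\Lambda D^2)$ it follows that $L^*(w+\beta)L\le(1+1/D)(w+\beta)$. Hence $\|L^i\|\le P$ and $\|g_j\|\le P$ for $i,j\le D$.

A *string* $S$ is a product $L^i$ or $L^i\,(g\mathsf B)\,L'^{\,l}$, where $L'$ may belong to another point of $\Omega$. Its length $|S|$ is the number of factors. For a deterministic operator $Y$ defined on $\mathbb C^N\otimes\mathcal V$, put
$$e(Y)^4=\|K^{-1}\operatorname{Tr}_1|Y|^4\|,$$
where $\operatorname{Tr}_1$ is the partial trace over $\mathbb C^N$. By (7), $e\le x^4$ for $\mathsf B^*$, $T(g)$ and $\Sigma(g)^\circ$. We claim that

$$\|YS\|\le P\,e(Y)\qquad\text{if }|S|\ge n.\tag{9}$$

Indeed $|Yg\mathsf B|^2=\Sigma(g^*|Y|^2g)$, with $\Sigma$ acting on the first factor. The zero mode contributes at most $\Lambda e(Y)^2$, by Cauchy-Schwarz. Let $Y_1^2$ be the modulus of the remainder. By (7),

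$$|Yg\mathsf B|^2\le\Lambda e(Y)^2+Y_1^2,\qquad\operatorname{Tr}_1Y_1^4\le\Lambda x^{38}\operatorname{Tr}_1|Y|^4.\tag{10}$$

Since $Y$ commutes with $\partial^*$, we get $\|YL\psi\|\le\Lambda\sqrt D\,(e(Y)\|\psi\|+\|Y_1\psi\|)$. We iterate, producing $Y_2,Y_3,\dots$. Each step costs $\Lambda\sqrt D$ and reduces $e$ by a factor $\Lambda x^{19/2}$. After $n$ steps we use $\|Y_n\|\le\sqrt N\,e(Y_n)$. This proves (9).

Next, let $T=T(g)$, and suppose that the index of an additional factor $\mathsf B$ is contracted with the input index of $T$. Then

$$\|TS_1\,g\mathsf B\,S_2\|\le Px^4\qquad\text{if }|S_1|+|S_2|\ge2n.\tag{11}$$

If $|S_1|\ge n$, this follows from (9). Otherwise $|S_2|\ge n$, and there are two cases.

- If $|S_1|=i\ge1$, apply (10) $i$ times to $Y=T$. Up to $Pe(T)$, there remains $(\Lambda\sqrt D)^i\|Y_ig\mathsf BS_2\|$. Now $e(Y_ig\mathsf B)^4\le\Lambda K^{-1}\operatorname{Tr}Y_i^4\le\Lambda(\Lambda x^{38})^i$, because $K^{-1}\operatorname{Tr}|T|^4\le\Lambda$ by (a). Apply (9).
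- If $S_1$ is empty, $Tg\mathsf B$ is the column $(\Sigma(gB_bg))_b$. By (7), $\sum_b\|\Sigma(gB_bg)\|_2^2\le\Lambda(x^{38}+\gamma)$, and (9) applies again.

Finally, commute $\partial$ through a string, using $[\partial_a,L]=\xi gB_a$. This produces $TS\partial$ and terms of the form (11). Hence

$$\|T\partial S\|+\|\mathcal ES\|\le Px^4\qquad\text{if }|S|>2n.\tag{12}$$

***Massive Modes.*** Let $B(s)$, $0\le s\le s_0$, be the Brownian motion with $B(1)$ distributed as $B$. Put $h_s=h+w^{-1/2}B(s)w^{-1/2}$. For $|z|\le2$ and $\operatorname{Im}z\ge s_0/4R$ define
$$G_s(z)=(h_s-z-i(s_0-s))^{-1},\qquad g_s=w^{-1/2}G_sw^{-1/2}.$$
Let $\mathcal Y=\{\frac12,\frac14,\dots,\frac1R\}$, $\eta_s=1/R+s_0-s$ and $z_*=is_0/R$, and put
$$\Xi_s=1+\sum_{y\in\mathcal Y}\operatorname{Im}g_s(iy).$$

Khintchine's inequality gives $\|B(s)\|\le Cn^{-8}$ and $\|B(s)\|_2\le\Lambda$. By a Neumann series, $g^0=w^{-1/2}(h_s-i)^{-1}w^{-1/2}$ is bounded, and the weight (4) built from $h_s$ lies between $(1\pm1/n)w$. The resolvent identity then gives $\|g_s(z)\|\le\Lambda/\eta_s$ and $\|g_s(z)-g(\zeta)\|_2\le R^C$ for $\zeta\in\Omega$. Comparing functions of $h_s$, we may write
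$$g_s(iy)=\Xi_s^{1/2}X\,\Xi_s^{1/2}\quad\text{with }\|X\|\le\Lambda,\qquad s_0/R\le y\le1.$$

Let $\zeta\in\Omega$ solve $\zeta=z+is_0+s(m(\zeta)-i)$. It exists by (b). Call $Y$ *thin* if $\|Y\|\le1$ and $e(Y)\le x$. We show that

$$\|F\,\Xi_s^{1/2}\|\le\Lambda x\quad\text{for }F=T(g_s)\text{ and }F=\Sigma(g_s)-m(\zeta)w,\tag{13}$$

$$\|F\,\Xi_s^{1/2}\|\le\Lambda\quad\text{for }F=Y\text{ and }F=Yg_s\mathsf B,\ \ Y\text{ thin}.\tag{14}$$

The same bounds hold with $g_s^*$ and $\bar m$.

A matrix polynomial $F$ of degree $j$ in the $J_a$ satisfies $\mathbb E\operatorname{Tr}(F^*F)^{n^2}\le N^C\|F\|_D^{2n^2}$, where $\|F\|_D$ is its Fock norm with $D=2n^2j$. So the bounds of the previous section hold for the random matrices themselves. For $j\le Cn$ we have $P=\Lambda$, and for $j\le R^3$ we have $P=R^C$.

The matrix $g_s(z)$ is the inverse expanded in (8), at $q^2=s/\xi^2\le1-R^{-2}$. The series truncated at $j=R^3$ inverts $g_s^{-1}$ up to $R^Ce^{-R/2}$, so we may use it in place of $g_s$. Split $F=F_<+F_>$ according to $j\le10n$ or $j>10n$.

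Consider (13). For $j\ge1$, every term of $\mathsf B^*g_j\mathsf B$ contains $\mathcal E$, or $\mathsf B^*L=\xi\partial^*T$, or $\tilde L\mathsf B=\xi T\partial$. With (c) for $j=0$, this gives $\|F_<\|\le\Lambda x$.

In $F_>$, the terms with $r\ge2$ are $O(R^Cx^2)$. A term with $r\le1$ contains a power $L^i$ with $i>2n$ preceded by $\mathsf B^*$ or $\mathcal E$, or the adjoint configuration. By (9) and (12), $\|F_>\|\le R^Cx^2$.

We next note that $\|F_<L'^{\,l}\|\le R^Cx^4$ for $l>2n$. Each term of $\mathsf B^*g_j\mathsf B$ ends in $T\partial$, or ends in $\mathcal EL^ig\mathsf B$, or equals $\mathsf B^*L^jg\mathsf B$. The first two cases are covered by (12). The third is covered by (9) if the indices are open, and by (11) if they are contracted and $j\ge1$. The remaining term of $F_<$ is $\Sigma(g)^\circ$, to which (9) applies.

Now expand $F_<\,g_s(iy)F_<^*$ by (8). Orders $j\le10n$ give $\Lambda x^2$. Higher orders give $R^Cx^3$, since they contain either a factor $\mathcal E$ or a long string next to $F_<$ or $F_<^*$. This proves (13). The same argument proves (14), with $\|F_<\|\le\Lambda$ and $\|F_>\|+\|F_<L'^{\,l}\|\le R^Cx$.

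Pair $\Sigma(g_s)-\Sigma(g(\zeta))$ with $w$, and use (7), (13) and $\langle w^2\rangle\ge1/C$. This gives

$$|\langle G_s(z)\rangle-i|\le\theta+R^Cx.\tag{15}$$

With (a), it follows that $\|\Xi_s^{1/2}w\|_2^2+\langle\Xi_s\Sigma(1)\rangle\le\Lambda$. Itô's formula reads

$$dg_s=-g_s\,dB(s)\,g_s+g_s(\Sigma(g_s)-iw)g_s\,ds.\tag{16}$$

The drift has operator norm at most $R^Cx^{1/2}$ and trace norm at most $R^CK$. Its norm $\|\cdot\|_2$ is therefore at most $R^Cx^{1/4}$.

We turn to products of two resolvents. Let $\rho=\langle\operatorname{Im}G_{s_0}(z_*)\rangle$ and $\ell'(X)=\langle X\operatorname{Im}g_{s_0}(z_*)\rangle/\rho$, and put $X^\bullet=X-\ell'(X)w$. Let $Y$ be a linear map on matrices that is thin for both left and right multiplication. We claim that for $X=Y^*\phi$ with $\|\phi\|=1$, uniformly in $\phi$,

$$|\ell'(X)|\le\Lambda,\qquad\langle\Xi_{s_0}X^\bullet\,\Xi_{s_0}X^{\bullet*}\rangle\le\Lambda R^{2/3}.\tag{17}$$

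First consider the vector $Yg_s(iy)$. In $\sum_a\|Y(g_sB_ag_s)\|^2$, write the last factor as $g^0$ plus a bounded multiple of $g_swg^0$. By (14) and the bounds after (15), the two parts are at most $\Lambda\langle\Xi_s\Sigma(1)\rangle$ and $\Lambda\|\Xi_s^{1/2}w\|_2^2$. The martingale part thus has rate at most $\Lambda$, and
$$\|Y(g_s-g_{s'})\|\le\Lambda|s-s'|^{1/2}+1/R .$$

Let $g^1$ and $g^2$ each be $g_s(iy_k)$ or its adjoint, and put $\Psi=g^1wg^2$. By (14), $\|Y\Psi\|\le\Lambda/\eta_s$. Going back a time $|y_1-y_2|^{2/3}$, or to time zero, and combining the last two bounds, we find
$$\|Y(g_s(iy_1)-g_s(iy_2))\|\le\Lambda(|y_1-y_2|^{1/3}+1/R).$$
The same bounds hold for the adjoints. In particular $u=Y\operatorname{Im}g_{s_0}(z_*)$ has norm at most $\Lambda$. Since $\ell'(X)=(u,\phi)/\rho$, this is the first claim.

In the second claim, terms containing the summand $1$ of $\Xi$ are at most $\Lambda$ by (14). In the others we take $y_1\in\mathcal Y$ and, at the cost of a constant, $y_2\in\frac34\mathcal Y$. Put $\eta=y_1+y_2+2(s_0-s)$. Writing $\Psi$ as a divided difference gives

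$$Y\Psi=2u/\eta+O(\Lambda\eta^{-2/3})\qquad\text{or}\qquad\|Y\Psi\|\le\Lambda\min\{1/\eta_s,R^{2/3}\},\tag{18}$$

for opposite or equal half-planes, respectively. The same holds for $\Psi^*$.

Apply (16) to the operator $\Gamma_s:\phi\mapsto Y(g^1(Y^*\phi)g^2)$. By (14), both variances of its martingale part have rate at most $\Lambda\eta_s^{-2}$. For example,
$$\sum_a\|Y(g^1B_ag^1Xg^2)\|^2\le\Lambda\,\|Yg^1\mathsf B\,\Xi_s^{1/2}\|^2\,\|\Xi_s^{1/2}Y^*\|^2\,\|g^2\|^2 .$$
The martingale is therefore $O(\Lambda R^{1/2})$.

By (7), the Itô cross term equals $v(Y\Psi)(Y\Psi^*)^*$ up to an error $O(1)$. The drift is also $O(1)$. Integrating (18), we obtain
$$\Gamma_{s_0}=\frac{2uu^*}{y_1+y_2}+O(\Lambda R^{2/3})$$
for opposite half-planes, and $\Gamma_{s_0}=O(\Lambda R^{2/3})$ otherwise.

Replacing $X$ by $X^\bullet$ in $\langle X^*g^1Xg^2\rangle$ adds three terms. By (15) and (18), for opposite half-planes they equal $-1$, $-1$ and $+1$ times the leading term, with the same error. For equal half-planes they are $O(\Lambda R^{2/3})$. The leading term cancels, and (17) follows.

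If $Y$ instead acts on $\mathbb C^N\otimes\mathbb C^N$ and is thin for both factors, the cross term for $Y(g^1\otimes g^2)Y^*$ contains $\mathbb EB\otimes B$ and is negligible by (7). In that case

$$\|Y(\Xi_{s_0}\otimes\Xi_{s_0})Y^*\|\le\Lambda R^{1/2}.\tag{19}$$

***Change of Scale.*** We now derive (6). Primes refer to the new window, in which $h'=Rh_{s_0}$ and $K'=K/R$. Put $\kappa=w'^{1/2}w^{-1/2}$. Then

$$R\kappa^*\kappa\le\Xi_{s_0}+1/n,\qquad\kappa\kappa^*\le Cw'+C/R,\qquad B'=\sqrt R\,\kappa B^\bullet\kappa^*,\qquad R\kappa^*g'(\zeta)\kappa=g_{s_0}(\zeta/R).$$

Let $\mathcal IX=\kappa X\kappa^*$, a map from the old matrix space to the new one. Equation (17) says that

$$\|\mathcal I(Y^*\phi)^\bullet\|_2'\le\Lambda R^{-1/6}\|\phi\|.\tag{20}$$

A functional of norm one has $e^4\le1/K$ and is thin. So (20) also gives $\|\mathcal IX^\bullet\|_2'\le\Lambda R^{-1/6}\|X\|_2$ for every deterministic matrix $X$.

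*Conditions (a)–(c).* Since $\sum_a|\ell'(B_a)|^2\le R^C\gamma$, replacing $B$ by $B^\bullet$ changes all quantities in (a)–(c) by at most $R^Cx^9$. Up to this error, $T'(g')=\kappa T(g_{s_0})\kappa^*$ and $\Sigma'(g')=\kappa\Sigma(g_{s_0})\kappa^*$. Hence (13) gives (c), with bound $\Lambda R^{-1/2}x\le x/2$. Together with (15), it also gives the first two bounds in (b).

With $\alpha_1=(1+1/n)\alpha+2\log_2R$, (13) yields $\Sigma(\Xi_{s_0}+1/n)\le\alpha_1w+\Lambda x$. Up to the same error,
$$\Sigma'(1)\le(\alpha_1+1)w'+\Lambda x/R,\qquad\langle w'\rangle'\le\alpha_1,\qquad\langle\Sigma'(1)\rangle'\le(1+1/n)^2\alpha^2+4\alpha_1\log_2R+1 .$$
This is (a).

*Recentering of $\mathcal D$.* By (16), $\mathcal D^\sharp g_s(z)$ has drift $O(R^Cx^{1/4}\tau)$ and martingale rate $O(R^C\gamma\tau^2)$. Thus

$$\|\mathcal D^\sharp(g_s(z)-g_0(z))\|_2\le R^Cx^{1/4}\tau.\tag{21}$$

Put $\sigma_1=\sigma+x^{1/4}\tau$. Cauchy's estimate then gives $\|\mathcal D^\sharp\Psi\|_2\le R^C\sigma_1$ for all products $\Psi$ formed at points of $i\mathcal Y\cup\{z_*\}$.

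Recentering replaces $\mathcal D$ by
$$\mathcal D^\bullet=\mathcal D-\Delta\otimes w-w\otimes\Delta+\ell'(\Delta)\,w\otimes w,\qquad\Delta=\mathcal D^\sharp\operatorname{Im}g_{s_0}(z_*)/\rho .$$
Here $\|\Delta\|_2\le R^C\sigma_1$. Moreover $\|\Delta\|\le R^Cp$. One bound in the minimum defining $p$ comes from $\|\Delta\|\le\sqrt K\|\Delta\|_2$, and the other from $\|\sum c_aB_a\|\le\Lambda|c|$ and its analogue for $B_0$.

*The bound $\epsilon'$.* We have $K^{-1}\operatorname{Tr}_1(\sum B_a\otimes B_a)^2=\sum\langle B_aB_b\rangle B_aB_b\le\Lambda\gamma$, and likewise for $B_0$ and for the $\flat$ form. Together with the Frobenius bound, this shows that the partial traces of $\mathcal D^2$ and $(\mathcal D^\flat)^2$ are at most $\Lambda Kp^2$.

Put $\epsilon_*=\epsilon+\Lambda Q^2p$. Then $|\mathcal D/\epsilon_*|^{1/2}$ and $|\mathcal D^\flat/\epsilon_*|^{1/2}$ are thin. By (19), the new $\mathcal D$ has norm at most $\Lambda R^{-1/2}\epsilon_*+R^Cp$.

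The new $\mathcal D^\flat$ is $\mathcal I\mathcal D^\flat\mathcal I^*+O(R^Cp)$. Decompose $\mathcal IY^*\phi=\mathcal I(Y^*\phi)^\bullet+\ell'(Y^*\phi)w'$ and use (17) and (20). This gives
$$\mathcal I\mathcal D^\flat\mathcal I^*=v_1\Sigma_0'+O(\Lambda R^{-1/6}\epsilon_*),\qquad|v_1|\le\Lambda\epsilon_*\le x.$$
We absorb the zero mode by setting $v'=v+v_1$. This costs at most $R^C\epsilon_*/K$ in each norm occurring in (d) and (e). It completes (b) and proves the bound $\epsilon'$.

*The bound $\delta'$.* We have $\mathcal D^\flat g_{s_0}(z)=\mathcal D^\flat g(z+\zeta_*)+O(R^C\epsilon)$ in $\|\cdot\|_2$. The first term is a multiple of $w$ plus a deterministic matrix of norm at most $\delta$. Apply (20) to that matrix. Recentering costs $R^C\tau$, and the bound $\delta'$ follows.

*The bound $\tau'$.* The function $f(z)=\mathcal D^\sharp(g(\zeta_*+z)-g(\zeta_*))$ vanishes at $0$ and has norm at most $\sigma$ for $|z|\le s_0/2$. Hence $\|f(z)\|_2\le\Lambda\sigma/R$ for $|z|\le4/R$. By (21), the matrix defining $\sigma'$ is, up to $R^C(x^{1/4}\tau+\epsilon_*/K)$, a bounded combination of $R\,\mathcal I$ applied to $f(z)^\bullet$, $f(z_*)^\bullet$ and their adjoints. So (20) gives

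$$\sigma'\le\Lambda R^{-1/6}\sigma+R^C(x^{1/4}\tau+\epsilon_*/K).\tag{22}$$

The first term in (e) does not contract, and it must be followed with a sharp constant. Put
$$\chi_s=\operatorname{Im}g_s(z_*)+(s_0/n)(\Xi_s+1/n).$$
Then $R\kappa^*\chi'\kappa\le\chi_{s_0}$. Since $\operatorname{Im}g(\zeta_*+iy)\le(1+y/s_0)\operatorname{Im}g(\zeta_*)$, we also have $\chi_0\le(1+C/n)\chi$.

The quantity $[\mathcal D]^2_{\chi_s}$ is a quadratic form in the four-index tensor $\mathcal D$, with one factor $\chi_s$ on each index. Apply (16). The terms are as follows.

- The drift is $O(R^Cx^{1/2}\tau^2)$.
- The martingale is $O(R^Cx^9\tau^2)$, since $\sum_a|(\phi,B_a\psi)|^2\le x^{18}$ for unit vectors by (7).
- A cross term between two row indices or two column indices contains $\mathbb EB\otimes B$ and is $O(R^Cx^{19}\tau^2)$.
- A cross term between a row index and a column index contains $\Sigma$, which we replace by $v\Sigma_0$ with the same error. The zero mode contracts the two indices with $\Psi$ or $\Psi^*$. This gives at most $R^C\|\mathcal D^\sharp\Psi\|_2^2$ if they belong to the same factor $B$, and at most $R^C\epsilon^2/K^2$ otherwise.

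Including the recentering and the change of $v$, we obtain

$$[\mathcal D']'_{\chi'}\le(1+C/n)[\mathcal D]_\chi+R^C(x^{1/4}\tau+\sigma+\epsilon_*/K).\tag{23}$$

Add $Q^{1/10}$ times (22), and use $\epsilon_*/K\le\epsilon/K+\Lambda Q^2\tau/\sqrt K$. This gives the bound $\tau'$ and completes the proof of (6).

***Random-Matrix Approach.*** It remains to start and to iterate the step. Let $K_2=Q^{20000}$, $K_1=K_2^{1000}$, $M=K_1^5$ and $\omega_0=M^{-10}$. We show that for $|E|\le x$ the matrix $\mathcal H$ is regular at $(E,\omega_0)$, with $v=1$ and

$$\alpha=n,\qquad\theta=Cx,\qquad\delta=x^{20},\qquad\epsilon=x^{22},\qquad\tau=1/K_1.\tag{24}$$

Suppose first that the blocks $W_a$ are CUE matrices. The estimates in this case fail with probability at most $e^{-n^2}$. Conjugation by a block-diagonal unitary turns $\mathcal U$ into the cyclic shift twisted by a CUE matrix $U$. It turns $V_a$ into $|a\rangle\langle a|\otimes Z_a$. After one further common Haar conjugation, the $Z_a$ are independent Haar conjugates of $Z$, independent of $U$.

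We have
$$(\mathcal H-z)^{-1}=(1+\mathcal U)\,[(i-z)-(i+z)\mathcal U]^{-1}.$$
This is a geometric series in $\mathcal U^{-1}$ with constant term $-1/(i+z)$. Normalized traces of powers of $U$ are exponentially small by concentration. So $\langle G\rangle=i+O(x)$ and $\langle w\rangle\le n/2$.

Condition on $U$. The numbers $\ell(w^{1/2}V_aw^{1/2})$ are exponentially small, and we drop the centering. As a function of the eigenphase $\varphi$ of $\mathcal U$, the weight satisfies $w\le C\omega_0/(\omega_0+|\varphi-\varphi_E|)$, where $\tan(\varphi_E/2)=E$. The spectrum of $\mathcal U$ is invariant under rotation by $2\pi/M$. The diagonal blocks of $w$ are all equal to one matrix $w_1$, with
$$\omega_0\le w_1\le C/M,\qquad2^{-n}\operatorname{Tr}w_1\le\Lambda\omega_0 .$$
A net argument gives $\|\Pi Z_a\Pi'\|^2\le C2^{-n}(\operatorname{rank}\Pi+\operatorname{rank}\Pi'+n^2)$ for fixed projections. Decomposing $w_1$ dyadically, we find
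$$\|B_a\|=\omega_0^{-1/2}\|w_1^{1/2}Z_aw_1^{1/2}\|\le\Lambda M^{-1/2}.$$

Up to exponentially small terms, $\mathbb EZ_aXZ_a=2^{-n}\operatorname{Tr}X$ and $\mathbb EZ_a\otimes Z_a=0$. To the same accuracy,

$$\mathbb E\,\Sigma(X)=\sum_{r=0}^{M-1}F_r\langle F_r^*X\rangle,\qquad F_r=w^{1/2}\sum_ae^{2\pi iar/M}|a\rangle\langle a|\;w^{1/2}.\tag{25}$$

The term $r=0$ is the zero mode. For $r\ne0$ the phase factor shifts $\varphi$ by $2\pi r/M$, so $\|F_r\|_2^2\le\Lambda M\omega_0$. For $r\neq0$ we also have $\langle F_r^*g\rangle=\langle F_r^*\rangle=0$.

Hoeffding's inequality for the sums over $a$ now bounds each of
$$\|\Sigma-\Sigma_0\|,\qquad\Big\|\sum B_a\otimes B_a\Big\|,\qquad\|\Sigma(g)-\langle G\rangle w\|,\qquad\|\Sigma(1)-\langle w\rangle w\|$$
by $\Lambda M^{-1/2}$. By concentration, $\langle B_aB_b\rangle=\delta_{ab}\langle w\rangle^2/M+O(M^{-10})$. Thus $[\mathcal D]_1\le\Lambda M^{-1/2}$. Interpolation with the trace norm gives $\|\Sigma(g)^\circ\|_2\le\Lambda M^{-1/4}$.

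The diagonal blocks of $T(g)$ are $O(\Lambda/M)$. Its off-diagonal part is a sum of $\log_2M$ direct sums of rectangles $b\in I'$, $a\in I$, with $I\cap I'=\emptyset$. Consider one rectangle and condition on the $B_b$ with $b\in I'$. Then $TT^*$ is a sum over $a$ of independent positive matrices of norm at most $\Lambda/M$. Its mean is bounded by the block matrix $[\mathbb E\Sigma(gB_bB_{b'}g^*)]_{bb'}$, where the mean is that in (25). This is $O(\Lambda/M)$. Chernoff's inequality gives $\|T(g)\|\le\Lambda M^{-1/2}$. These estimates imply (24) with room to spare.

Now return to the circuit. Each estimate just obtained has the form $\|F\|\le b$, with $b$ an inverse polynomial in $n$ and $F$ built from $G$, $w^{1/2}$ and the $V_a$ by sums, products and traces. Truncate the geometric series and approximate the square root on $[\omega_0,C]$. Then $F$ is uniformly within $1/N$ of a polynomial in the blocks, of degree ${\rm poly}(n)$ and with coefficient sum $e^{{\rm poly}(n)}$.

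For $d\ge n^{C_0}$ with $C_0$ large, property (ii) shows that the trace moment of $F^*F$ of order $\lceil n^{3/2}\rceil$ is essentially its Haar value. Markov's inequality gives $\|F\|\le3b$ for the circuit. This proves (24).

We iterate (6) at the scales $\omega_j=\omega_0R^{-j}$, as long as $K\ge Q^{61}$. The map $E\mapsto E'$ is continuous and moves points by at most $n\sqrt\omega$. So regularity at all energies of an interval passes to a slightly smaller interval, and it persists on $|E|\le3x/4$.

There are at most $Cn/\log R$ steps. By induction, $\alpha\le Cn$, $\theta\le x^{1/2}$, $\delta\le x^{20}$, $\epsilon\le x^{22}$ and $\tau\le C/\min(K,K_1)\le x^{60}$. The hypotheses of the step therefore remain valid.

Moreover, (6) with $p\le K^{1/2}\tau$ shows that $\Theta=K\tau+Q^2\epsilon+\delta$ satisfies $\Theta'\le R^{-1/8}\Theta$. When $K$ first falls below $K_1$, we have $\Theta\le C$. At the last scale $\omega$ with $K\ge K_2$ it follows that

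$$K\tau,\ \epsilon,\ \delta\ \le\ K^{-101}.\tag{26}$$

Let $t_*$ be the total variance added by the complete iteration. Condition (24) survives an exponentially small perturbation. We may therefore also start the iteration after a delay, chosen so that the scale $\omega$ is reached at time $t_*$. Thus $H_*=H_{t_*}$ satisfies (26) at scale $\omega$, and it satisfies (b) at a scale below $\omega K^{-199/200}$. We call the latter the fine local law.

***Equivalence.*** Condition on $H_*$. Fix a label $i$ with $|\lambda_i(H_*)|\le x/2$, and use the window at $E=\lambda_i(H_*)$ of scale $\omega$. We add a last piece of variance $\omega t$, with $t=K^{-99/100}$. Up to a rigid shift, this gives $h+\sqrt t\,\tilde V$ with $\tilde V=w^{-1/2}Bw^{-1/2}$.

Let $\Pi_1$ and $\Pi_2$ be the spectral projections of $h$ onto $|h|\le K^{-1/10}$ and $|h|\le1$. We first show that compression to $\Pi_2$ does not change the gaps near the label $i$.

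Let $|u|\le K^{-0.48}$. Since $\|B\|\le\Lambda$, the resolvent on the complement of $\Pi_1$ has a Neumann series with ratio $\Lambda\sqrt tK^{1/10}$, and that block keeps its inertia. The Schur complement on $\Pi_1$ is

$$\Pi_1\big[h-u+\sqrt t\,\tilde V-t\tilde V(1-\Pi_1)h^{-1}\tilde V\big]\Pi_1+O(K^{-1.2}).\tag{27}$$

For the compressed matrix, $1-\Pi_1$ is replaced by $\Pi_2-\Pi_1$. The difference is $t$ times $\Pi_1BfB\Pi_1$, up to the bounded factors $w^{-1/2}$ on either side, where $f=(1-\Pi_2)(wh)^{-1}$.

We have $\|f-\operatorname{Re}g(i)\|_2\le\Lambda$. By (26), the mean $\Sigma(f)$ is a multiple of $w$ up to $O(\Lambda/K)$. Also by (26), $\|\Sigma(X)\|\le\Lambda K^{-1/10}\|X\|$ whenever $X$ has rank at most that of $\Pi_1$, which is $O(K^{9/10})$. Replace one factor $B$ by an independent copy (Gaussian decoupling) and apply Khintchine's inequality. The fluctuation of $\Pi_1BfB\Pi_1$ then has expected norm at most $\Lambda K^{-1/20}$.

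With probability $1-o(1)$, the two matrices (27) therefore differ by a scalar $O(\Lambda t)$ and an error $o(1/K)$. The compressed eigenvalues with labels $i,\dots,i+\nu$ lie within $\Lambda\sqrt t$ of zero. Counting negative eigenvalues shows that the two sets of gaps agree up to $o(1/K)$.

By (26), the covariance of $\Pi_2\tilde V\Pi_2$ is within $K^{-100}$ of that of $\sqrt v\,\Pi_2H_{\rm GUE}\Pi_2$ plus a random scalar. These Gaussian matrices can be coupled with error $o(1/K)$. We have thus reached a matrix $\Pi_2h+\sqrt{t'}\,H'_{\rm GUE}$ of size $N'\asymp K$, where $H'_{\rm GUE}$ has standard normalization and $t'\asymp t$.

We now use the gap theorem of Landon and Yau [19], in its complex Hermitian form. Let a deterministic matrix of size $N'$ and bounded norm have a Stieltjes transform whose imaginary part lies between two positive constants for $|\operatorname{Re}z|\le b$ and $\eta_0\le\operatorname{Im}z\le10$. Suppose that $\eta_0\ge1/N'$, $b\le N'^{-c}$ and $N'^c\eta_0\le t'\le N'^{-c}b$ for some $c>0$. Add $\sqrt{t'}$ times a GUE matrix. Then, at every label whose classical position lies in $[-b/2,b/2]$, the joint gap distribution, unfolded with the free-convolution density, is asymptotically that of the GUE. In the bulk the latter does not depend on the label [20], so it gives the sine-process value $\Phi(O)$.

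The fine local law supplies the hypothesis, with $\eta_0=K^{-199/200}$ and $b=K^{-1/10}$. The classical position of our label is $O(\sqrt{t'})$. The free convolution satisfies $m_{\rm fc}(z)=m_{\Pi_2h}(z+t'm_{\rm fc}(z))$ with $\operatorname{Im}m_{\rm fc}\asymp1$ [19]. Its level density at that position is therefore $(1+o(1))K/\pi$, or $(1+o(1))N/\pi$ in the original units.

Hence the conditional expectation of $O(\{N(\lambda_{i+l}-\lambda_i)/\pi\}_l)$ tends to $\Phi(O)$, uniformly in $i$. The last piece of noise is exponentially small. By the local law, the labels in (3) agree, up to a fraction $o(1)$, with the $(1+o(1))xN/2\pi$ labels for which $|\lambda_i(H_*)|\le x/4$. Equation (3) now gives $\Phi_n(O)\to\Phi(O)$, as claimed.

***Discussion.*** We have shown that random circuits of polynomial depth have CUE level spacings. The result is subject to the following restrictions. (i) The exponent $C_0$ is very large, and we have not tried to reduce it. Circuits of bounded depth, including the usual Floquet models with two layers per period, are not covered, and for them the conjecture remains open. (ii) The gates carry continuous phases. These supply the Gaussian perturbation in (2), so the proof does not apply to finite gate sets. (iii) The geometry enters only through the gap of the moment operator. Any circuit whose blocks have the two properties listed under *Mixing* is covered. (iv) We treat unitary symmetry, and the spacing distribution is averaged over circuits.

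The gap is used once, at an inverse polynomial energy scale. Below that scale the moments of the circuit no longer resolve the window. The recursion (6) takes over and shows that the modes other than the zero mode stay massive as the window shrinks. Only the quantity $\tau$, which measures how far the available perturbations are from spanning the window isotropically, fails to contract. It is nearly conserved, and that is why polynomially many phases suffice.
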